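\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\lec}{\lesssim}
\newcommand{\wk}{\rightharpoonup}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Rm}{Rm}
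\DeclareMathOperator{\Lev}{Lev}

\begin{document}

\title[Radial Schr\"odinger maps]
{Scattering and blowup for 2D radial Schr\"odinger maps into K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that radial Schr\"odinger maps from $\R^2$ into any Hermitian
symmetric space are global and scatter, whatever their energy. For the
hyperbolic plane this answers a question of Gustafson and Koo. We also find
the exact range of coefficients for which all solutions of their cubic,
non-local Schr\"odinger equation are global; the hyperbolic plane lies on its
boundary. Finally, we show that the result for maps does not extend to all
compact K\"ahler targets: for a suitable K\"ahler metric on a complex torus, a
smooth radial solution blows up in finite time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Let $\cN$ be a K\"ahler manifold with complex structure $J$. A
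{\it Schr\"odinger map} $u(t,\cdot):\R^2\to\cN$ is a solution of
\begin{equation}\label{SM}
 u_t=J\tau(u),\qquad u(0)=u_0,
\end{equation}
where $\tau(u)=\sum_j D_j\p_ju$ and $D$ is the covariant derivative. When
$\cN=\Sp^2$ this is the Landau-Lifshitz equation $u_t=u\times\Delta u$. The
flow conserves $E(u)=\frac12\|\nabla u\|_{L^2}^2$, and so does the scaling
$u\mapsto u(\mu^2t,\mu x)$, so the problem is energy critical.

We consider {\it radial} maps, $u=u(t,r)$ with $r=|x|$. Call a map
{\it regular} if it is smooth and $D^k\nabla u\in L^2$ for all $k\ge0$. A
{\it regular solution} is smooth in $(t,x)$, with these norms locally bounded
in time. Our first result is the following.

\begin{thm}\label{thm:SM}
Let $\cN$ be a complete K\"ahler manifold with parallel curvature tensor, that
is, a Hermitian symmetric space or a quotient of one. For every regular radial
$u_0$, equation \eqref{SM} has a unique global regular radial solution. It obeys
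\[
 \|\nabla u\|_{L^4(\R\times\R^2)}\le C,\qquad
 \sup_{t\in\R}\|D^k\nabla u(t)\|_{L^2}\le C_k\|D^k\nabla u_0\|_{L^2},
\]
with constants depending only on $\cN$, $k$ and $E(u_0)$. In a suitable frame,
$\nabla u$ scatters in $L^2$ as $t\to\pm\infty$. The flow extends continuously
to all radial data of finite energy, and the $L^4$ bound and scattering persist.
\end{thm}

The frame, and the topology on finite-energy maps, are specified in
Section~\ref{maps}. Among the targets covered are $\Hy^2$, complex projective
and hyperbolic spaces, Grassmannians, and all closed Riemann surfaces of
constant curvature.

For $\cN=\Sp^2$, global well-posedness for radial $H^2$ data and scattering
are due to Gustafson and Koo \cite{GK}, who left the case of $\Hy^2$ open.
Bejenaru, Ionescu, Kenig and Tataru then treated $1$-equivariant maps into
$\Sp^2$ of energy below $4\pi$ \cite{BIKT2}, and $m$-equivariant maps into
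$\Hy^2$ of any energy \cite{BIKT3}. The latter result requires $m\neq0$, which
excludes radial maps. Small energy solutions are global \cite{CSU,BIKT1}, for
every compact K\"ahler target \cite{Li}. Non-radial maps into $\Sp^2$ can blow
up by concentrating a harmonic map \cite{MRR,P}, and can fail to scatter even
below energy $4\pi$ \cite{W,CH}.

Finite-energy radial harmonic maps are constant, and Struwe \cite{St} proved
that radial {\it wave} maps from $\R^{1+2}$ into any compact manifold stay
smooth. One would therefore hope that Theorem~\ref{thm:SM} holds for every
compact K\"ahler target. It does not.

\begin{thm}\label{thm:blowup}
There is a smooth K\"ahler metric on a complex torus of dimension $9$ for
which \eqref{SM} has a regular radial solution on an interval $[-t_0,0)$ with
\[
 |\nabla u(t,x)|^2=t^{-2}\,\Pi(|x|/|t|)+O(1)
\]
uniformly in $x$. Here $\Pi$ is smooth, positive on $(0,\infty)$, and
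exponentially decaying. In particular, energy concentrates at the origin and
$\|\nabla u(t)\|_{L^\infty}\sim|t|^{-1}$ as $t\uparrow0$.
\end{thm}

We have not tried to lower the dimension, and we do not know whether such
blowup occurs for a Riemann surface of variable curvature. Nor do we address
the conjecture of \cite{BIKT3} on maps into $\Hy^2$ without symmetry.

Theorem~\ref{thm:SM} is proved through the generalized Hasimoto transform of
Chang, Shatah and Uhlenbeck \cite{CSU}. The coordinates $q\in\C^n$ of $u_r$ in
a frame which is parallel along rays solve a system of the form
\begin{equation}\label{NLS}
 iq_t=-\Delta q+\frac{q}{r^2}+V[q]q,\qquad
 V[q]=K\int_r^\infty B(q)\frac{d\rho}{\rho}-\frac\la2B(q),
\end{equation}
with $K=\la=1$ and $B$ given by the curvature. In general we allow any
$K,\la\in\R$ and $B(q)=B(q,q)$, where $B$ is a symmetric real-bilinear map
from $\C^n\times\C^n$ to the Hermitian matrices such that
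\begin{equation}\label{B}
 B(ip,iq)=B(p,q),\qquad
 \langle B(p,p')q,q'\rangle=\langle B(q,q')p,p'\rangle .
\end{equation}
Here $\langle\cdot,\cdot\rangle$ is the real inner product. We put
$\cQ(q)=\langle B(q)q,q\rangle$. As in \cite{GK}, it helps to use
$w=e^{i\theta}q$, where $\theta$ is the polar angle. Let $X$ be the subspace of
$L^2(\R^2;\C^n)$ consisting of functions of this form. Then $B(w)=B(q)$, and
\eqref{NLS} reads
\begin{equation}\label{NLSw}
 iw_t+\Delta w=F(w):=V[q]w,\qquad w(0)=\phi\in X.
\end{equation}
The {\it mass} is $\|w\|_{L^2}^2$, and $w$ {\it scatters} if
$e^{-it\Delta}w(t)$ has limits in $L^2$ as $t\to\pm\infty$.

The {\it scalar case} $n=1$, $B(q)=|q|^2$ is the family of equations introduced
in \cite{GK}. The sphere corresponds to $K=\la=1$ and the hyperbolic plane to
$K=\la=-1$. The main result of \cite{GK} is global existence and scattering
when $K\ge\max(\la/2,\la/4)$. We determine the optimal range.

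\begin{thm}\label{thm:NLS}
Consider the scalar case.
\begin{enumerate}
\item If $K\ge\min(\la,\la/4)$, then every solution with data in $X$ is global
and scatters, and its $L^4_{t,x}$ norm is bounded in terms of its mass.
\item If $K<\min(\la,\la/4)$, then there is a non-zero solution
$w=e^{i\omega t}\phi$ with $\omega>0$ and $\phi$ Schwartz, and there is a
solution with Schwartz data which blows up in finite time.
\end{enumerate}
\end{thm}

The range can be read off from a family of formal identities. Throughout
Sections~\ref{rule}--\ref{solitons} we write
\[
 f=r^{1/2}q,\qquad g=rq .
\]
For $\gamma\ge0$, sufficiently smooth and decaying solutions satisfy
\begin{multline*}
 \frac{d}{dt}\int_0^\infty r^\gamma\im(\bar f\cdot f_r)\,dr
 =\int_0^\infty\Big\{2\gamma r^{\gamma-2}|g_r|^2
 +\tfrac12(\gamma-1)^2(3-\gamma)r^{\gamma-4}|g|^2\\
 +\Big(K-\frac{\gamma+1}4\la\Big)r^\gamma\cQ(q)\Big\}\,dr .
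\end{multline*}
The cases $\gamma=1$ and $\gamma=0$ are the virial and Morawetz identities of
\cite{GK}, whose argument needs both to have a sign. The quadratic part remains
non-negative up to $\gamma=3$. At that value the quartic part vanishes if
$K=\la$, whatever the sign of the curvature. We will show that either endpoint,
by itself, is enough.

\begin{thm}\label{thm:sys}
Assume \eqref{B} and one of the conditions
\[
 \mathrm{(A)}\ \ (K-\la)\cQ\ge0\text{ on }\C^n,\qquad\qquad
 \mathrm{(B)}\ \ (4K-\la)\cQ\ge0\text{ on }\C^n.
\]
Then every solution of \eqref{NLSw} is global and scatters, and its $L^4_{t,x}$
norm is bounded in terms of its mass.
\end{thm}

This contains Theorem~\ref{thm:NLS}(1). Like \cite{GK}, we prove it by the
concentration-compactness method of Kenig and Merle \cite{KM}, in the
mass-critical form of \cite{TVZ,KTV}. The starting point is the local theory.
Below, $L^p(I)$ means $L^p(I\times\R^2)$.

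\begin{prop}\label{prop:local}
\begin{enumerate}
\item Each $\phi\in X$ has a unique solution
$w\in C(I;X)\cap L^4_{loc}(I;L^4)$ on a maximal interval $I=(T_-,T_+)$, and
mass is conserved. If $S_+(\phi):=\|w\|_{L^4([0,T_+))}$ is finite, then
$T_+=\infty$ and $w$ scatters forward; likewise for
$S_-(\phi):=\|w\|_{L^4((T_-,0])}$. Each element of $X$ is the scattering state
of a solution defined near $+\infty$, and of one defined near $-\infty$.
\item If $0\in I'$ and $\|e^{it\Delta}\phi\|_{L^4(I')}$ is small enough, then
$I'\subset I$ and $\|w\|_{L^4(I')}\le2\|e^{it\Delta}\phi\|_{L^4(I')}$.
\item Let $0\in I'$, $v\in C(I';X)$ and $\|v\|_{L^4(I')}\le A$. If
\[
 \e:=\|v(0)-\phi\|_{L^2}+\|iv_t+\Delta v-F(v)\|_{L^{4/3}(I')}
\]
is small enough in terms of $A$, then $I'\subset I$ and
$\|w-v\|_{L^\infty L^2\cap L^4(I')}\le C(A)\e$.
\item If $0\in I'$ and $\|w\|_{L^4(I')}\le A$, then
$\|\nabla^kw\|_{L^\infty L^2\cap L^4(I')}\le C_k(A)\|\nabla^k\phi\|_{L^2}$. If
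$\phi\in H^\infty$, then $w\in C^\infty(I;H^\infty)$, and we call $w$ smooth.
\item The scaling $w\mapsto\mu w(\mu^2t,\mu x)$, and for $T\in\R\setminus I$ the
pseudo-conformal transformation
\begin{equation}\label{pc}
 \tilde w(s,x)=|s|^{-1}e^{i|x|^2/4s}\,w(T-1/s,\,x/|s|),
\end{equation}
map solutions to solutions. They preserve mass, and preserve the $L^4$ norm on
corresponding time intervals.
\end{enumerate}
\end{prop}

Define the {\it length scale} $\ell(\phi)$ of $\phi\ne0$ by
$\int e^{-|x|^2/\ell^2}|\phi|^2dx=\frac12\|\phi\|_{L^2}^2$. It is continuous on
$X\setminus\{0\}$.

\begin{prop}\label{prop:min}
Assume \eqref{B}, and suppose the conclusion of Theorem~\ref{thm:sys} fails.
Then there is $M_c\in(0,\infty)$ such that
\[
 \cB=\{\phi\in X:\ \|\phi\|_{L^2}^2=M_c,\ S_+(\phi)=S_-(\phi)=\infty\}
\]
is non-empty, and $\cB_1=\{\phi\in\cB:\ell(\phi)=1\}$ is compact in $L^2$ and
bounded in $H^{2/3}$.
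\end{prop}

The regularity here is obtained at the natural scale of {\it every} minimal
solution, so we do not need the three blowup scenarios of \cite{KTV,GK}. This
rests on an exterior Strichartz bound which depends only on the mass
(Lemma~\ref{ext}). We combine it with the double Duhamel argument of
\cite{CKSTT}, in the form described in \cite{KV}.

In Section~\ref{rule} we show that $\cB$ is empty under (A) or (B), by
producing a minimal solution with bounded lifespan and then excluding it by
convexity. The two propositions are proved in Section~\ref{enemy}.
Sections~\ref{solitons}, \ref{maps} and \ref{torus} prove
Theorems~\ref{thm:NLS}(2), \ref{thm:SM} and \ref{thm:blowup} respectively.

\section{Non-existence of minimal blowup solutions}\label{rule}

Here we deduce Theorem~\ref{thm:sys} from Propositions~\ref{prop:local} and
\ref{prop:min}. Assume (A) or (B), and suppose the theorem fails. A
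{\it minimal solution} is a maximal solution $w$ with values in $\cB$; we write
$\ell(t)=\ell(w(t))$. By scaling, the compactness of $\cB_1$ and its $H^{2/3}$
bound give
\begin{equation}\label{basic}
 \ell(t)^2\lec\min(t-T_-,\,T_+-t),\qquad
 \|w(t)\|_{\dot H^{1/2}}^2\lec\ell(t)^{-1}.
\end{equation}

\subsection{The monotonicity formula}

For a weight $\psi(r)$, put
\[
 \cM[\psi](w)=\int_0^\infty\psi\im(\bar f\cdot f_r)\,dr
 =\int_0^\infty\psi\im(\bar q\cdot q_r)\,r\,dr .
\]
Since $|\nabla w|^2=|q_r|^2+|q|^2/r^2$, the underlying sesquilinear form is
bounded on $L^2\times\dot H^1$ and, after an integration by parts, on
$\dot H^1\times L^2$. By interpolation,
\begin{equation}\label{Mbound}
 |\cM[\psi](w)|\lec(\|\psi\|_{L^\infty}+\|r\psi'\|_{L^\infty})
 \|w\|_{\dot H^{1/2}}^2 .
\end{equation}
In case (A), fix a smooth $\psi$ with $\psi=r^3$ on $[0,1]$, $\psi'>0$ on
$(0,\infty)$, and $\psi'=r^{-2}$ on $[2,\infty)$. In case (B), take
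$\psi\equiv1$. Set $\psi_R=R^3\psi(r/R)$ and $\cM_R=\cM[\psi_R]$.

\begin{lem}\label{mor}
For a smooth solution of mass at most $M$,
\[
 \frac{d}{dt}\cM_R\ge
 \begin{cases}
 6\int_0^Rr|g_r|^2dr-C_M\int_R^\infty|f|^2dr&\text{in case (A)},\\[3pt]
 \frac32\int_0^R|f|^2dr&\text{in case (B)}.
 \end{cases}
\]
\end{lem}

\begin{proof}
By scaling take $R=1$. We have
\begin{equation}\label{1D}
 if_t+f_{rr}=\Big(\frac3{4r^2}+V\Big)f,
\end{equation}
with $V$ Hermitian. Hence $j=\im(\bar f\cdot f_r)$ satisfies
\begin{equation}\label{laws}
 \p_t|f|^2=-2j_r,\qquad
 j_t=\tfrac12\p_r^3|f|^2-2\p_r|f_r|^2+\frac{3|f|^2}{2r^3}-\langle V_rf,f\rangle .
\end{equation}
By \eqref{B}, $\p_r\cQ(q)=2\langle(\p_rB(q))q,q\rangle$, so
$-\langle V_rf,f\rangle=K\cQ+\frac\la4r\p_r\cQ$. Multiply by $\psi$, integrate,
and substitute $f=r^{-1/2}g$ in the term containing $|f_r|^2$. There are no
boundary terms, since $q$ is smooth and odd in $r$. We obtain
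\begin{multline*}
 \frac{d}{dt}\cM_1=\int_0^\infty\Big\{\frac{2\psi'}r|g_r|^2
 +\Big(\frac{3\psi}{2r^3}-\frac{3\psi'}{2r^2}+\frac{\psi''}r-\frac{\psi'''}2\Big)|f|^2\\
 +\Big(K\psi-\frac\la4(r\psi)'\Big)\cQ(q)\Big\}\,dr .
\end{multline*}
Case (B) follows at once.

In case (A), the coefficient of $|f|^2$ vanishes on $[0,1]$, and the last term
there is $(K-\la)r^3\cQ\ge0$. On $[1,\infty)$ both coefficients are bounded and
$\psi'/r\gtrsim r^{-3}$. Let $m_k=\int_k^{k+1}|f|^2dr$ for $k\ge1$. With norms
taken in $L^2([k,k+1],dr)$, the one-dimensional Sobolev inequality gives
\[
 \int_k^{k+1}|q|^4dr\lec k^{-4}\big(\|g\|^4+\|g\|^3\|g_r\|\big)
 \lec\e k^{-3}\|g_r\|^2+m_k^2+\e^{-1}m_k^3 .
\]
Choose $\e$ small, sum in $k$, and use $m_k\le M$.
\end{proof}

\begin{lem}\label{mono}
There are $A_0,c>0$ with the following property. If $w$ is minimal, $t_1<t_2$,
and $R\ge A_0\max_{[t_1,t_2]}\ell$, then
\begin{equation}\label{incr}
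 \cM_R(w(t_2))-\cM_R(w(t_1))\ge c(t_2-t_1).
\end{equation}
Consequently
\begin{equation}\label{length}
 t_2-t_1\lec\big(\max_{[t_1,t_2]}\ell\big)^3\big(\ell(t_1)^{-1}+\ell(t_2)^{-1}\big).
\end{equation}
\end{lem}

\begin{proof}
We claim that there are $A_0,c,\delta>0$ such that the lower bound in
Lemma~\ref{mor} is at least $c$ for any smooth element of $X$ within distance
$\delta$ of some $\phi\in\cB$, provided $R\ge A_0\ell(\phi)$. Otherwise,
rescaling and using the compactness of $\cB_1$, we find smooth
$\phi_k\to\phi\in\cB_1$ and $R_k\to\infty$ for which that lower bound has
$\limsup\le0$. The mass of $\phi_k$ outside radius $R_k$ tends to zero. In case
(B) this is already a contradiction. In case (A) we get
$\int_0^{R_k}r|\p_rg_k|^2dr\to0$. So $r|\phi|$ is constant, which is impossible
for a non-zero $L^2$ function.

Let $w_N$ be the smooth solution with $w_N(t_1)=P_{\le N}w(t_1)$, where
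$P_{\le N}$ is the Littlewood-Paley projection. As $w(t_1)\in H^{2/3}$,
Proposition~\ref{prop:local} gives, uniformly on $[t_1,t_2]$ for large $N$,
\[
 \|w_N-w\|_{L^2}\lec_w N^{-2/3},\qquad\|\nabla w_N\|_{L^2}\lec_w N^{1/3}.
\]
Thus $\|w_{2N}-w_N\|_{\dot H^{1/2}}\lec_w N^{-1/6}$, and $w_N\to w$ in
$C([t_1,t_2];H^{1/2})$ along dyadic $N$. The claim gives \eqref{incr} for $w_N$,
and \eqref{Mbound} lets us pass to the limit. Finally, \eqref{length} follows
from \eqref{incr}, \eqref{Mbound} and \eqref{basic}.
\end{proof}

\subsection{Reduction to a bounded lifespan}

\begin{lem}\label{ends}
Let $w$ be minimal, and suppose $\ell(t)$ is bounded near an endpoint $T$ of
its lifespan. Then $T$ is finite, and there are $t_k\to T$ with
$\ell(t_k)^2\sim|T-t_k|$.
\end{lem}

\begin{proof}
Say $T=T_+$; the other case is symmetric. If $\limsup_{t\to T}\ell>0$, then
$T=\infty$ by \eqref{basic}. Letting $t_2\to\infty$ in \eqref{length}, along a
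sequence on which $\ell$ is bounded below, gives a contradiction. So
$\ell(t)\to0$. For large $k$, let $t_k$ be the last time at which
$\ell=2^{-k}$. Then $t_k\uparrow T$, and $t_{k+1}-t_k\lec4^{-k}$ by
\eqref{length}. Hence $T-t_k\lec4^{-k}$. The reverse bound is in \eqref{basic}.
\end{proof}

\begin{lem}\label{bounded}
There is a minimal solution whose lifespan is a bounded interval.
\end{lem}

\begin{proof}
Suppose first that every minimal solution is global, and let $w$ be one. By
Lemma~\ref{ends} there are $t_k\to\infty$ with
$L_k:=\ell(t_k)=\max_{[0,t_k]}\ell\to\infty$. Put
$w_k(t,x)=L_kw(t_k+L_k^2t,L_kx)$. Along a subsequence, $w_k(0)$ converges in
$\cB_1$. So $w_k$ converges in $C_{loc}(\R;L^2)$ to a minimal solution $v$. At
time $-t_k/L_k^2$ the length scale of $w_k$ is $\ell(0)/L_k\to0$, which forces
$t_k/L_k^2\to\infty$. Hence $\ell(v(t))\le1$ for all $t\le0$, contradicting
Lemma~\ref{ends}.

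So some minimal solution has lifespan $I\ne\R$. Apply \eqref{pc} with
$T\notin\bar I$. The result has mass $M_c$ and infinite $L^4$ norm toward both
ends of the bounded interval $\{1/(T-t):t\in I\}$, so it is minimal.
\end{proof}

\subsection{The case of a bounded lifespan}

Let $w$ be as in Lemma~\ref{bounded}. By \eqref{basic}, $\ell$ is bounded, so
Lemma~\ref{ends} applies at both endpoints.

\begin{lem}\label{moment}
For $T=T_\pm$ and $t_k$ as in Lemma~\ref{ends}, we have
$\int|x||w(t_k,x)|^2dx\to0$.
\end{lem}

\begin{proof}
Let $\phi\in\cB_1$ be the rescaling of $w(t_k)$, and put
$\beta=\ell(t_k)^2/(4(T-t_k))$, so that $|\beta|\sim1$. The transform \eqref{pc}
of $w$ is minimal, and its value at $s=1/(T-t_k)$ is a rescaling of
$e^{i\beta|x|^2}\phi$. As $\ell$ depends only on the modulus,
$e^{i\beta|x|^2}\phi\in\cB_1$.

Thus both $\phi$ and $e^{i\beta|x|^2}\phi$ are bounded in $H^{2/3}$.
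Translating either one by $h$ changes it by $O(|h|^{2/3})$ in $L^2$, and
comparing the two gives
\[
 \|(e^{2i\beta x\cdot h}-1)\phi\|_{L^2}\lec|h|^{2/3},\qquad|h|\le1 .
\]
Squaring and averaging over $|h|\le1/L$, we get
$\int_{|x|>L}|\phi|^2\lec L^{-4/3}$ for $L\ge1$. So $\int|x||\phi|^2\lec1$,
that is, $\int|x||w(t_k)|^2\lec\ell(t_k)$.
\end{proof}

\noindent{\it Proof of Theorem~\ref{thm:sys}.}
Fix $R\ge A_0\sup\ell$, and let
\[
 \Psi(r)=\int_0^r\psi_R(\rho)\,d\rho\lec_R r,\qquad
 y(t)=\int_0^\infty\Psi|f(t,r)|^2dr>0 .
\]
Let $\chi$ be a smooth decreasing cutoff, equal to $1$ near $0$, and define
$y_L$ in the same way with $\psi_R\chi(\cdot/L)$ in place of $\psi_R$. By
\eqref{laws} and the approximation in Lemma~\ref{mono},
\[
 y_L(t_2)-y_L(t_1)=2\int_{t_1}^{t_2}\cM[\psi_R\chi(\cdot/L)](w(t))\,dt .
\]
As $L\to\infty$ the integrand converges boundedly to $\cM_R(w(t))$, by
\eqref{Mbound} and density. Since $y$ is finite at the times $t_k$, it is
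finite everywhere, and $y'=2\cM_R(w)$. By \eqref{incr}, $y$ is convex. By
Lemma~\ref{moment}, it tends to $0$ along sequences approaching both endpoints.
Hence $y\le0$, a contradiction. $\Box$

\section{Minimal mass blowup solutions}\label{enemy}

This section uses \eqref{B}, but neither (A) nor (B).

\subsection{The local theory}

{\it Proof of Proposition~\ref{prop:local}.}
Write $\cI(h)(x)=\int_1^\infty h(\sigma x)\,d\sigma/\sigma$, and for $a,b\in X$
put $\cV(a,b)=K\cI(B(a,b))-\frac\la2B(a,b)$. Thus $F(w)=\cV(w,w)w$. Minkowski's
inequality gives $\|\cI h\|_{L^2}\le\|h\|_{L^2}$, so that, as in \cite{CSU,GK},
\begin{equation}\label{tri}
 \|\cV(a,b)c\|_{L^{4/3}}\lec\|a\|_{L^4}\|b\|_{L^4}\|c\|_{L^4}.
\end{equation}
This estimate, the Strichartz inequality, and the fact that $V$ is Hermitian
are all that the usual proofs of (1)--(3) for the cubic NLS require
\cite{C,KV}.

For (4) we need in addition
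\begin{equation}\label{der}
 \|\nabla^kF(w)\|_{L^{4/3}}\lec\|w\|_{L^4}^2\|\nabla^kw\|_{L^4}.
\end{equation}
By the Gagliardo-Nirenberg product inequality, it suffices to bound
$\|\nabla^k\cI(B(w))\|_{L^2}$ by $\|w\|_{L^4}\|\nabla^kw\|_{L^4}$. For $k=1$ we
have $|\nabla\cI(B(w))|=|B(w)|/r\lec|w||\nabla w|$. For $k\ge2$, we use that
$B(w)$ vanishes at the origin, so that $\cI(B(w))$ differs from
$-\int_0^1B(w)(\sigma x)\,d\sigma/\sigma$ by a constant. Therefore
\[
 \|\nabla^k\cI(B(w))\|_{L^2}\le\int_0^1\sigma^{k-2}d\sigma\,
 \|\nabla^kB(w)\|_{L^2}\lec\|w\|_{L^4}\|\nabla^kw\|_{L^4}.
\]
Time regularity follows from the equation. Part (5) holds as for the cubic NLS,
because $B$ is unaffected by phases and $\cI$ commutes with dilations. (A
conformal invariance of this kind for the gauged Landau-Lifshitz equation was
noted in \cite{D}.) $\Box$

\subsection{Compactness}

We use the following consequence of the linear profile decomposition of Merle
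and Vega \cite{MV} (see also \cite{Bo}). Suppose $\phi_j$ is bounded in
$L^2(\R^2)$ and $\|e^{it\Delta}\phi_j\|_{L^4(\R)}\not\to0$. Then, after
rescaling each $\phi_j$ and passing to a subsequence, there are
$t_j,x_j,\xi_j$ such that $e^{-ix\cdot\xi_j}(e^{it_j\Delta}\phi_j)(x+x_j)$ has
a non-zero weak limit $\varphi$.

If $\phi_j\in X$, then $(x_j,\xi_j)$ is bounded, as in the radial case
\cite{TVZ}. Indeed, the modulus of the inner product of $e^{it_j\Delta}\phi_j$
with $e^{ix\cdot\xi_j}\varphi(x-x_j)$ is unchanged when the latter is rotated
about the origin. If $|x_j|+|\xi_j|\to\infty$, any number of distinct rotations
are asymptotically orthogonal, and Bessel's inequality is violated. So we may
take $x_j=\xi_j=0$.

Let $M_c$ be the supremum of those $M$ for which $S_++S_-$ is bounded on
$\{\|\phi\|_{L^2}^2\le M\}$. Then $M_c>0$, and under the hypothesis of
Proposition~\ref{prop:min}, $M_c<\infty$.

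\begin{lem}\label{PS}
If $\limsup\|\phi_j\|_{L^2}^2\le M_c$ and both $S_\pm(\phi_j)\to\infty$, then,
after rescaling, a subsequence of $\phi_j$ converges in $L^2$ to an element of
$\cB$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:local}(2) and the above, we may assume
$e^{it_j\Delta}\phi_j\wk\phi\ne0$, where $t_j\equiv0$ or $t_j\to\pm\infty$. Put
$\eta_j=e^{it_j\Delta}\phi_j-\phi$ and $t_*=-\lim t_j$. Then
$\limsup\|\eta_j\|_{L^2}^2\le M_c-\|\phi\|_{L^2}^2$.

Suppose $\|\phi\|_{L^2}^2<M_c$. Let $v$ be the solution with
$e^{-it\Delta}v(t)\to\phi$ as $t\to t_*$. Let $z_j$ be the solution with
$z_j(-t_j)=e^{-it_j\Delta}\eta_j$. These are global and uniformly bounded in
$L^4(\R)$, and
\[
 z_j(t)=e^{it\Delta}\eta_j-i\int_{-t_j}^te^{i(t-s)\Delta}F(z_j(s))\,ds .
\]
By local smoothing and the Christ-Kiselev lemma \cite{CK}, $z_j$ is locally
bounded in $L^2_tH^{1/2}_x$. With the equation, this gives $z_j\to z$ in
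$L^p_{loc}(\R\times\R^2)$ for all $p<4$, along a subsequence. The part
$\sigma>\Lambda$ of $\cI$ has norm at most $1/\Lambda$ on $L^2$. It follows that
$\cV(z_j,z_j)\to\cV(z,z)$ in $L^p_{loc}$ for $p<2$, and that $F(z_j)\wk F(z)$ in
$L^{4/3}$. Hence $z=-i\int_{t_*}^te^{i(t-s)\Delta}F(z)\,ds$ with $z\in L^4(\R)$.
By Strichartz and \eqref{tri}, $z=0$.

Now approximate $v\in L^4$ and $\cV(v,v)\in L^2$ by bounded, compactly supported
functions. We find that $\cV(v,z_j)\to0$ in $L^2$, and that $\cV(v,v)z_j$ and
$\cV(z_j,z_j)v$ tend to $0$ in $L^{4/3}$. So $v+z_j$ solves \eqref{NLSw} up to
an error tending to $0$ in $L^{4/3}(\R)$, and it equals $\phi_j+o(1)$ at time
$-t_j$. Proposition~\ref{prop:local}(3) then bounds $S_\pm(\phi_j)$, a
contradiction.

Thus $\|\phi\|_{L^2}^2=M_c$ and $\eta_j\to0$. If $t_j\to\pm\infty$, the free
evolution of $\phi_j$ tends to $0$ in $L^4$ on one of the two half-lines, and
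one of $S_\pm(\phi_j)$ stays bounded. So $t_j\equiv0$ and $\phi_j\to\phi$. By
Proposition~\ref{prop:local}(3), $\phi\in\cB$.
\end{proof}

A sequence as in Lemma~\ref{PS} exists, by the definition of $M_c$ and time
translation, so $\cB\ne\emptyset$. The lemma and the continuity of $\ell$ show
that $\cB_1$ is compact.

As a consequence, every minimal solution satisfies
\begin{equation}\label{weak}
 e^{-it\Delta}w(t)\wk0\qquad\text{as }t\to T_\pm .
\end{equation}
Indeed, for Schwartz $\phi,\varphi$, the dispersive estimate and Plancherel give
\[
 |\langle\ell^{-1}\phi(\cdot/\ell),e^{it\Delta}\varphi\rangle|
 \lec\min(\ell/|t|,\,1/\ell).
\]
This tends to $0$ if $|t|\to\infty$. It also does so if $t$ tends to a finite
endpoint, since then $\ell(t)\to0$ by compactness and the local theory.
Approximating $\cB_1$ by finitely many Schwartz functions gives \eqref{weak}.

\subsection{An exterior estimate}

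\begin{lem}\label{ext}
For any solution of mass at most $M$, and any compact interval $I'$ in its
lifespan with $|I'|\le R^2$,
\[
 \|f\|_{L^4_tL^\infty_r(I'\times[R,\infty))}\le C_M .
\]
\end{lem}

\begin{proof}
By scaling, subdivision and approximation, we may assume that $R=1$, that $w$ is
smooth, and that $I'=[0,T]$ with $T$ small in terms of $M$. We will use
\begin{equation}\label{point}
 |Vf|\lec r^{-1}|f|^3+Mr^{-2}|f| .
\end{equation}
Let $S(a)=\|f\|_{L^4_tL^\infty_r(I'\times[a,\infty))}$, which is finite. Take
$\frac12\le a<b\le1$ and $d=b-a$. Let $\chi$ be a cutoff which vanishes for
$r\le a$ and equals $1$ for $r\ge a+d/2$. By \eqref{1D}, $h=\chi f$ solves, on
the whole line,
\[
 ih_t+h_{rr}=H+G,\qquad G=2(\chi'f)_r-\chi''f,
\]
where $|H|\lec_M(|f|^3+|f|)1_{r\ge a}$. Split $h=h_0+h_++h_-$ by smooth Fourier
multipliers $m_0,m_\pm$, supported in $|\xi|\le2$ and $\pm\xi\ge1$ respectively.
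The part $h_0$ is bounded pointwise in terms of $M$.

For $h_+$ we use Duhamel's formula starting from the {\it final} time $T$. Its
kernel is
\[
 k(\tau,x)=\frac1{2\pi}\int e^{i(x\xi+\tau\xi^2)}m_+(\xi)\,d\xi,\qquad\tau\ge0 .
\]
We have $|k|\lec\tau^{-1/2}$ by van der Corput's lemma. So the one-dimensional
Strichartz estimates hold, and the data and $H$ contribute at most
\[
 C_M+C_M\big\||f|^3\big\|_{L^{4/3}_tL^1_r(r\ge a)}\le C_M+C_MT^{1/2}S(a).
\]
The contribution of $G$ to the region $r\ge b$ involves only $x\ge d/2$. There
the phase has derivative $x+2\tau\xi\ge d/2$, and three integrations by parts
give $|k|+|k_x|\lec d^{-3}$. So $G$ contributes at most $C_Md^{-5}$.

The part $h_-$ is treated in the same way, starting from time $0$. For small $T$
we conclude that
\[
 S(b)\le C_M(b-a)^{-5}+2^{-6}S(a).
\]
Iterating along the radii $\frac12+2^{-j-1}$, $j\ge0$, gives $S(1)\le C_M$.
\end{proof}

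\subsection{Regularity}

We finish the proof of Proposition~\ref{prop:min} by bounding $\cB_1$ in
$H^{2/3}$. We need the following form of the weighted Strichartz estimate of
\cite{KTV}:
\begin{equation}\label{wS}
 \Big\|\int e^{-it\Delta}\big(e^{i\theta}r^{-1/2}h(t,r)\big)dt\Big\|_{L^2}
 \lec\|h\|_{L^{4/3}_tL^1(dr)} .
\end{equation}
It follows by the $TT^*$ argument, because in terms of $f$ the free propagator
has a kernel of modulus $\sqrt{r\rho}\,|J_1(r\rho/2t)|/(2|t|)\lec|t|^{-1/2}$.

Let $\e>0$ be small. By compactness, after a rescaling which depends only on
$\e$, every $\phi\in\cB_1$ satisfies $\|e^{it\Delta}\phi\|_{L^4([-1,1])}\le\e$.
Let $w$ be the solution with this data. Constants below may depend on $M_c$, but
not on $\e$ or $\phi$. Let $N\ge4$ be dyadic, and let $P_N$ be the
Littlewood-Paley projection to $N/2\le|\xi|\le2N$.

Take a smooth radial $\zeta_0$, equal to $1$ for $|x|\le\frac14$ and to $0$ for
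$|x|\ge\frac12$, and put $\zeta(t,x)=\zeta_0(x/(N|t|))$. Duhamel's formula for
$w$ on $[0,1]$, and for $(1-\zeta)w$ on $[1,T]$, gives
\begin{equation}\label{split}
 \phi=e^{-iT\Delta}w(T)+Z_++E_T+Y_T,\qquad1<T<T_+,
\end{equation}
where
\begin{gather*}
 Z_+=i\int_0^1e^{-it\Delta}F(w)\,dt,\qquad
 E_T=i\int_1^Te^{-it\Delta}(1-\zeta)F(w)\,dt,\\
 Y_T=-\Big[e^{-it\Delta}\zeta w\Big]_{t=1}^{t=T}
 -i\int_1^Te^{-it\Delta}\big((i\zeta_t-\Delta\zeta)w
 +2\nabla\cdot(w\nabla\zeta)\big)dt .
\end{gather*}
Note that $Y_T$ does not involve the nonlinearity. There is a similar formula,
with terms $Z_-$, $E_{T'}$, $Y_{T'}$, for $T_-<T'<-1$.

{\it The exterior term.} For $t\in[\tau,2\tau]$ with $\tau\ge1$, the function
$1-\zeta$ is supported in $r\ge N\tau/4\ge\tau^{1/2}$. Treat the first term in
\eqref{point} by \eqref{wS} and Lemma~\ref{ext}, and the second in $L^1_tL^2_x$.
This time interval then contributes $\lec(N\tau)^{-1}\tau^{1/2}+(N\tau)^{-2}\tau$.
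Summing over dyadic $\tau$, we get $\|E_T\|_{L^2}\lec N^{-1}$, and likewise for
$E_{T'}$.

{\it The interior term.} Each term and integrand in $Y_T$ or $Y_{T'}$ has the
form $e^{-it\Delta}(a+\nabla\cdot a')$, where $a$ and $a'$ are supported in
$|x|\le N|t|/2$ and have $L^1$ norm $\lec N|t|$. Let $t\ge1$, $t'\le-1$ and
$|x|\le N(t-t')/2$. By non-stationary phase, the kernel of
$P_N^2e^{i(t-t')\Delta}$ and its first two derivatives are
$O(N^4(N^2(t-t'))^{-5})$ at $x$. Hence, uniformly in $T$ and $T'$,
\[
 |\langle P_NY_T,P_NY_{T'}\rangle|\lec N^{-4}.
\]
Let $T\to T_+$ and then $T'\to T_-$, along sequences for which $E_T\wk E_+$ and
$E_{T'}\wk E_-$. By \eqref{weak} and \eqref{split},
\[
 |\langle P_N(\phi-Z_+-E_+),P_N(\phi-Z_--E_-)\rangle|\lec N^{-4}.
\]
Expanding and using Cauchy-Schwarz, we obtain
\begin{equation}\label{PN}
 \|P_N\phi\|_{L^2}\lec\|P_NZ_+\|_{L^2}+\|P_NZ_-\|_{L^2}+N^{-1}.
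\end{equation}

{\it The short-time term.} Put $b_N=\|\hat\phi\|_{L^2(|\xi|>N)}$, and
\[
 \kappa_N=\|\min(1,|\xi|/N)\hat\phi\|_{L^2}\lec N^{-1}+\sum_{1\le L\le N}\frac LNb_L ,
\]
the sum being over dyadic $L$. Let $v$ be the solution with data
$P_{\le N}\phi$. On $[-1,1]$ both $v$ and $w$ are $O(\e)$ in $L^4$, and
$\|w-v\|_{L^4}+N^{-1}\|\nabla v\|_{L^4}\lec\kappa_N$. By \eqref{tri} and
\eqref{der},
\[
 \Big(\sum_{L\ge N}\|P_LZ_\pm\|_{L^2}^2\Big)^{1/2}
 \lec\|F(w)-F(v)\|_{L^{4/3}}+N^{-1}\|\nabla F(v)\|_{L^{4/3}}\lec\e^2\kappa_N .
\]
Square-summing \eqref{PN} over frequencies at least $N$ now gives
\[
 b_N\lec N^{-1}+\e^2\sum_{1\le L\le N}\frac LNb_L .
\]
For small $\e$, induction on $N$ yields $b_N\lec N^{-3/4}$. This proves
Proposition~\ref{prop:min}. $\Box$

\section{Solitons for the non-local NLS}\label{solitons}

Here we prove Theorem~\ref{thm:NLS}(2). Assume $K<\min(\la,\la/4)$, and put
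$\kappa=\la-K>0$. It suffices to find a soliton $q=e^{i\omega t}Q(r)$ with
$e^{i\theta}Q$ Schwartz, since \eqref{pc} turns its restriction to a half-line
into a solution that blows up in finite time.

\subsection{The ODE}

With $W=\omega+K\cI(Q^2)$, we must solve
\[
 Q''+\frac{Q'}r-\frac Q{r^2}=\Big(W-\frac\la2Q^2\Big)Q,\qquad W'=-\frac{KQ^2}r .
\]
The function $\varphi=Q/r$ satisfies the four-dimensional radial equation
$\varphi''+3\varphi'/r=(W-\frac\la2Q^2)\varphi$. So for given $Q'(0)>0$ and
$W(0)$ there is a unique local solution. It depends continuously on the data,
$\varphi$ is smooth and even, and it continues as long as $Q$ stays bounded. By
scaling, only $\beta=W(0)/Q'(0)\in\R$ matters.

Put $s=\log r$, $g=rQ$ and $v=r^2W-\frac\la2g^2$. With a dot denoting $d/ds$,
\begin{equation}\label{ODE}
 \dot g=p,\qquad\dot p=2p+vg,\qquad\dot v=2v+\kappa g^2-\la gp .
\end{equation}
Near $s=-\infty$ we have $g,p>0$. Note that
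\begin{equation}\label{degen}
 g>0,\ p=v=0\quad\Longrightarrow\quad\dot p=0,\ \ddot p>0,\ \dot v>0 .
\end{equation}

\begin{lem}\label{tail}
If $g$ is positive, monotone and bounded near $s=+\infty$, then $W\to\omega>0$,
and $Q$ and all its derivatives decay exponentially in $r$.
\end{lem}

\begin{proof}
Since $g$ is bounded, $W$ has a limit $\omega$, and
\[
 v(s)=\omega e^{2s}+\int_0^\infty e^{-2\sigma}\big(Kg(s+\sigma)^2-\la g(s)^2\big)d\sigma .
\]
If $\omega<0$, then $Q$ changes sign by Sturm's theorem. If $\omega=0$, the
boundedness of $g$ forces
\[
 p(s)=-\int_0^\infty e^{-2\sigma}(vg)(s+\sigma)\,d\sigma .
\]
Either $g$ has a positive limit, or it decreases to $0$ and then $|p|\lec g^3$.
In both cases $g(s+\sigma)/g(s)\to1$ boundedly, for each $\sigma$. Therefore
$v/g^2\to-\kappa/2$ and $p/g^3\to\kappa/4$. But then the positive function
$g^{-2}$ has derivative tending to $-\kappa/2$, which is impossible.

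So $\omega>0$, and $Q''+Q'/r=(\omega+O(r^{-2}))Q$ with $Q\to0$. Exponential
decay follows by comparison, and for the derivatives from the equation.
\end{proof}

\subsection{Shooting}

We first define an open, forward invariant region $\cT$ in which $g\ne0$. If
$\la\le0$, take $\cT=\{g,p,v>0\}$. If $\la>0$, put $g_*^2=6/(\la-4K)$ and
\[
 \mathcal E=p^2-pg-\tfrac12g^2-vg^2-\tfrac\la4g^4 .
\]
From \eqref{ODE},
\begin{equation}\label{Lyap}
 \dot{\mathcal E}=3\mathcal E+\tfrac32g^2(1-g^2/g_*^2)\le3\mathcal E+\tfrac38g_*^2,
\end{equation}
and $e^{-3s}\mathcal E\to0$ as $s\to-\infty$. We take
$\cT=\{\mathcal E<-g_*^2/8\}$; note that $\mathcal E\ge0$ where $g=0$.

Let $\cA$ be the set of $\beta$ for which $g$ has a zero, and has exactly one
critical point before its first zero, this being a non-degenerate maximum. The
set $\cA$ is open.

\begin{lem}
The set $\cA$ is neither empty nor all of $\R$.
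\end{lem}

\begin{proof}
Take $W(0)=-1$ and $Q'(0)=a\to0$. Then $g/a\to2rJ_1(r)$, whose $r$-derivative
is $2rJ_0(r)$. So very negative $\beta$ lie in $\cA$. If $\la\le0$ and
$\beta>0$, the orbit starts in $\cT$, so $\beta\notin\cA$.

Now let $\la>0$, $W(0)=1$ and $Q'(0)=a\to0$. As long as
$\frac12\le W-\frac\la2Q^2\le2$, the Riccati equation for $\varphi$ gives
$0\le\varphi'/\varphi\le\sqrt2$. Then $Q/r\le Q'$, so $|W-1|\le|K|Q^2/2$. Hence
these bounds persist until $Q$ reaches a small constant $\e$, independent of
$a$. This happens at a finite radius $r_1$, and $r_1\to\infty$ as $a\to0$. By
\eqref{Lyap},
\[
 r_1^{-3}\mathcal E(r_1)=\int_0^{r_1}\Big(\frac32\varphi^2-\Big(\frac\la4-K\Big)Q^4\Big)dr
 \le\frac{3\e^2}{2r_1}-c\e^4,
\]
since $\varphi$ is increasing and $Q'/Q\le3$ on $[r_1-1,r_1]$. So for small $a$
the orbit enters $\cT$ before $g$ vanishes, and $\beta\notin\cA$.
\end{proof}

Let $\beta$ be a boundary point of $\cA$. Then $\beta\notin\cA$, and by
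continuous dependence its orbit avoids $\cT$ for as long as $g$ stays positive.

{\it Step 1: $p$ has a zero.} Suppose $p>0$ on the whole interval of existence.

If $\la\le0$, then $v\le0$ and $\dot p\le2p$, so the solution is global. From
$\dot v\ge2v+\kappa g^2$, $v\le0$ and the monotonicity of $g$ we get
$v\le-\kappa g^2/2$. Then $\dot p\le2p-\kappa g^3/2$ and $p>0$ give
$p\ge\kappa g^3/4$. So $g$ blows up at a finite $s$, a contradiction.

If $\la>0$, then $g$ is unbounded, by Lemma~\ref{tail}. Once $g$ is large,
$z=p/g>0$ satisfies
\[
 \dot z=z-\mathcal E/g^2-\tfrac12-\tfrac\la4g^2\le z-\tfrac\la8g^2 .
\]
Again the solution is global, and positivity of $z$ gives $z\ge\la g^2/8$. This
is the same contradiction.

{\it Step 2: the first zero $s_1$ of $p$ is a non-degenerate maximum of $g$.}
Clearly $v(s_1)\le0$. Suppose $v(s_1)=0$. If $\la\le0$, the orbit enters $\cT$
by \eqref{degen}. If $\la>0$, then $\mathcal E(s_1)<-g(s_1)^2/2<0$. By
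\eqref{Lyap}, $e^{-3s}\mathcal E$ increases from $0$ while $g<g_*$, so
$g(s_1)>g_*$. Again the orbit is in $\cT$. Hence $v(s_1)<0$.

{\it Step 3: $g>0$ and $p<0$ for all $s>s_1$.} Suppose $p$ first returns to
zero while $g>0$. By \eqref{degen}, this point is a non-degenerate minimum of
$g$. That persists for nearby $\beta$, which is impossible since $\beta$ is a
limit of points of $\cA$. Nor can $g$ reach zero before $p$ does, since
$\beta\notin\cA$.

Lemma~\ref{tail} now applies, and $W=\omega+K\cI(Q^2)$. This gives the soliton,
and completes the proof of Theorem~\ref{thm:NLS}. $\Box$

\section{Global Schr\"odinger maps into symmetric spaces}\label{maps}

Here we prove Theorem~\ref{thm:SM}. Lifting to the universal cover, we may
assume that $\cN$ is the product of a Euclidean factor and a semisimple
Hermitian symmetric space. We recall some standard facts \cite{H}. One has
$\cN=G/H$, where $G$ is the product of the translation group of the first factor
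and the identity component of the isometry group of the second. It is a closed
matrix group. Its Lie algebra is $\mathfrak h\oplus\C^n$, where $\C^n$ is the
tangent space at the base point and $J=i$. The group $H$ acts unitarily on
$\C^n$ and preserves the curvature tensor $\Rm$. For $a,b\in\C^n$ and
$A\in\mathfrak h$ the brackets are $[a,b]=-\Rm(a,b)\in\mathfrak h$ and
$[A,a]=Aa$.

Define $B(a,b)=i\Rm(a,ib)$. The symmetries of a K\"ahler curvature tensor show
that $B$ is symmetric and Hermitian, and satisfies \eqref{B}. For $\Sp^2$ and
$\Hy^2$ one gets $B(q)=|q|^2$ and $B(q)=-|q|^2$. We take $K=\la=1$, so that (A)
holds.

\subsection{Regular solutions}

A lift $\Phi(t,r)\in G$ of a radial map $u$ is a unitary frame along $u$. It can
be chosen parallel along rays, which means that
\begin{equation}\label{frame}
 \Phi^{-1}d\Phi=q\,dr+(p+A)\,dt,\qquad q,p\in\C^n,\quad A\in\mathfrak h .
\end{equation}
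In this frame $u_r$, $u_t$ and $\tau(u)$ have coordinates $q$, $p$ and
$q_r+q/r$. At each time the frame is parallel on all of $\R^2$, so
\begin{equation}\label{norms}
 |\nabla u|=|w|,\qquad\|D^k\nabla u\|_{L^2}\sim\|\nabla^kw\|_{L^2}.
\end{equation}
The integrability conditions for \eqref{frame} are
\begin{equation}\label{flat}
 q_t+Aq=p_r,\qquad A_r=\Rm(q,p).
\end{equation}
Equation \eqref{SM} says that $p=i(q_r+q/r)$. In that case the second condition
reads $A_r=i\p_rV[q]$. If moreover $A=iV[q]$, the first condition is
\eqref{NLS}.

Given a regular $u_0$, lift it to obtain $\Phi_0$ and
$\phi=e^{i\theta}q_0\in X\cap H^\infty$. Theorem~\ref{thm:sys} and
Proposition~\ref{prop:local}(4) provide a global smooth solution $q$. Extend it
as an odd function of $r\in\R$, and put $p=i(q_r+q/r)$ and $A=iV[q]$, which are
smooth and even. Then \eqref{flat} holds on the $(t,r)$ plane. So \eqref{frame}
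has a unique solution with $\Phi(0,\cdot)=\Phi_0$, and it is even in $r$. Its
projection to $\cN$ is a global regular solution of \eqref{SM}. The bounds in
Theorem~\ref{thm:SM} follow from \eqref{norms}, and $w$ scatters.

For uniqueness, lift any regular radial solution with data $u_0$ as in
\eqref{frame}, starting from $\Phi_0$. Then $A-iV[q]$ is a continuous function
of $t$ alone. We remove it by multiplying $\Phi$ on the right by a curve in $H$
starting at the identity. Now $q$ solves \eqref{NLS}, so it is the solution
found above, and \eqref{frame} determines $\Phi$.

\subsection{Finite energy}

A radial map of finite energy has a lift with
$\Phi^{-1}\Phi_r=q\in L^2(r\,dr;\C^n)$. It is therefore described by the pair
$(\Phi(1),q)\in G\times L^2(r\,dr;\C^n)$, modulo the action of $H$. We use the
quotient topology, in which regular maps are dense. By Theorem~\ref{thm:sys}
and Proposition~\ref{prop:local}(3), the flow of $q$ is continuous from $L^2$ to
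$C(\R;L^2)\cap L^4(\R)$. It remains to show that $\Phi(t,1)$ also extends
continuously.

Write $\Phi(t,r)=\Phi(t,1)h(t,r)$, where $h_r=hq$ and $h(t,1)$ is the identity.
Locally uniformly in $r>0$, $h(t,\cdot)$ depends continuously on $q(t)\in L^2$.
Given a bound on the energy, choose a bump function $\chi\ge0$ of integral $1$,
supported so near $r=1$ that $\bar h(t)=\int\chi h\,dr$ is always within
$\frac12$ of the identity. For a regular solution put
$m(t)=\int\chi\Phi\,dr=\Phi(t,1)\bar h(t)$. Regard $q$, $Jq$ and $A$ as matrices
in the Lie algebra of $G$. By \eqref{frame} and an integration by parts,
\[
 m'=m\,\bar h^{-1}\int h\Big[\Big(\frac\chi r-\chi'-\chi q\Big)(Jq)+\chi A\Big]dr .
\]
The coefficient in this linear ODE is a continuous function of $q(t)\in L^2$.
So if the data of a sequence of regular solutions converge, then
$\Phi(t,1)=m\bar h^{-1}$ converges locally uniformly in $t$, to a limit which
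depends continuously on the limiting data. This completes the proof of
Theorem~\ref{thm:SM}. $\Box$

\section{Blowup for a compact K\"ahler target}\label{torus}

Here we prove Theorem~\ref{thm:blowup}. We first choose densities which satisfy
the local conservation laws, then a map which realizes them, and last the
target. This order is borrowed from Tao's construction of blowup for systems of
NLS \cite{T}, where the object designed last is a potential.

We look for a metric $\g$ on $\C^9$, with K\"ahler form $\Omega=\g(i\cdot,\cdot)$,
and a solution
\begin{equation}\label{ansatz}
 u(t,r)=U(\vt,y,b),\qquad\vt=1/t,\quad y=r/|t|,\quad b=t<0,
\end{equation}
where $U$ is $2\pi$-periodic in $\vt$ and smooth across $b=0$. Let $\T$ be the
circle, and put $\Xi=-\p_\vt-by\p_y+b^2\p_b$. Then \eqref{SM} follows from
\begin{equation}\label{res}
 \mathcal R:=i\,\Xi U+D_yU_y+U_y/y=0 .
\end{equation}

\subsection{The conservation laws}

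Suppose the pullbacks of $\g$ and $\Omega$ by $U$ have coefficients independent
of $\vt$, and $U^*\Omega=d\mu\wedge d\vt+\nu\,dy\wedge db$. For
$j\in\{y,\vt,b\}$,
\[
 \g(\mathcal R,U_j)=U^*\Omega(\Xi,\p_j)+y^{-1}\p_y(y\g_{yj})-\tfrac12\p_j\g_{yy}.
\]
So $\mathcal R$ is orthogonal to $U_y,U_\vt,U_b$ exactly when
\begin{equation}\label{cons}
\begin{aligned}
 \mu_y-b^2\nu+\tfrac12y^{-2}\p_y(y^2\g_{yy})&=0,\\
 b^2\mu_b-by\mu_y+y^{-1}\p_y(y\g_{y\vt})&=0,\\
 \mu_b-by\nu+y^{-1}\p_y(y\g_{yb})-\tfrac12\p_b\g_{yy}&=0 .
\end{aligned}
\end{equation}
These equations are linear in the five {\it densities}
$\mu,\nu,\g_{yy},\g_{y\vt},\g_{yb}$.

For the flat metric $\g^0$, a component $e^{im\vt}Z(y,b)$ contributes
$\mu=\frac m2|Z|^2$ and $\nu=\im(\bar Z_yZ_b)$. It solves \eqref{res} if
\[
 \mathcal LZ:=mZ-ibyZ_y+ib^2Z_b+Z_{yy}+Z_y/y=0 .
\]
If $Z_y=e^{iby^2/4}Q(y)$, a direct computation gives
$\p_y\mathcal LZ=e^{iby^2/4}(\Delta-y^{-2}+m)Q$. In terms of the Bessel
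functions $J_0$ and $K_0$, define
\begin{align*}
 Z_k^{in}&=1+\int_0^ye^{ib\sigma^2/4}\p_\sigma[J_0(k\sigma)]\,d\sigma,\\
 Z_k^{out}&=-\int_y^\infty e^{ib\sigma^2/4}\p_\sigma[K_0(k\sigma)]\,d\sigma .
\end{align*}
These solve $\mathcal LZ=0$ with $m=k^2$ and $m=-k^2$ respectively, as one sees
by evaluating $\mathcal LZ$ at $y=0$ and $y=\infty$. So
\[
 U^{in}=(e^{i\vt}Z_1^{in},e^{4i\vt}Z_2^{in}),\qquad
 U^{out}=(e^{-i\vt}Z_1^{out},e^{-4i\vt}Z_2^{out})
\]
are flat solutions, and their densities satisfy \eqref{cons}. For both,
$\g_{yy}$ is independent of $b$. Also $\mu^{in}=\frac52$ at $y=0$.

At $b=0$, the determinants of the pairs $(U_\vt,U_y)$ for these two solutions
are non-zero multiples of
\begin{align*}
 J_0(y)J_1(2y)-2J_0(2y)J_1(y)&=\tfrac38y^3+O(y^5)&&(y\to0),\\
 K_0(y)K_1(2y)-2K_0(2y)K_1(y)&=-(1+o(1))K_0(y)K_0(2y)&&(y\to\infty).
\end{align*}
Fix $y_1$ small and $y_2$ large, so that these do not vanish on $(0,y_1]$ and
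$[y_2,\infty)$ respectively, $J_0$ is positive and decreasing on $[0,y_1]$, and
\[
 \int_0^{y_1}\g^{in}_{yy}\frac{dy}y+\int_{y_2}^\infty\g^{out}_{yy}\frac{dy}y<\frac52 .
\]

\begin{lem}\label{glue}
There is a smooth solution of \eqref{cons}, for $y>0$ and $|b|\le1$, which
agrees with the densities of $U^{in}$ for $y\le y_1$ and with those of $U^{out}$
for $y\ge y_2$, and for which $\g_{yy}=\Pi(y)>0$ is independent of $b$.
\end{lem}

\begin{proof}
Choose smooth $\Pi(y)>0$ and $\nu(y,b)$ with the prescribed values in the two
end regions, such that
\[
 \int_0^\infty\Pi\,\frac{dy}y=\frac52,\qquad
 \int_0^\infty\nu\,dy=\int_0^\infty y^2\nu\,dy=0 .
\]
Put $\mu=-\frac12\Pi+\int_y^\infty(\Pi/\sigma-b^2\nu)\,d\sigma$. This solves the
first equation, vanishes at infinity, and equals $\frac52$ at $y=0$. So it has
the right values in both end regions. Multiplying the first equation by $y^2$
and integrating gives $\int_0^\infty y\mu\,dy=0$ for all $b$.

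Now define $y\g_{y\vt}$ and $y\g_{yb}$ by integrating the other two equations
from $y=0$. They have the right values for $y\le y_1$. The vanishing of
$\int y\mu\,dy$ and $\int y^2\nu\,dy$ shows that both tend to $0$ as
$y\to\infty$. Hence they also have the right values for $y\ge y_2$.
\end{proof}

\subsection{The map}

From now on $\mu,\nu$ denote the densities of Lemma~\ref{glue}. Let $\chi_0(y)$
be smooth, equal to $1$ for $y\le y_1$ and to $0$ for $y\ge y_2$. Let
$\mu^0,\nu^0$ be the flat densities of $(\chi_0U^{in},(1-\chi_0)U^{out})$, and put
\[
 a=\tfrac12(\mu-\mu^0),\qquad c=\int_0^b(\nu-\nu^0)\,db' .
\]
Both are supported in $y_1\le y\le y_2$. Take $0<y_0<y_1$, $y_3>y_2$, and a
smooth $\chi(y)\ge0$ which equals $1$ on $[y_1,y_2]$ and is positive exactly on
$(y_0,y_3)$. Finally let
\[
 \Gamma(y,b)=(1+ib)^{-1}\exp\Big(-\frac{b^2y^2}{4(1+ib)}\Big).
\]
In the variables $(t,r)$ this is the free solution $e^{it\Delta}e^{-r^2/4}$, so
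its densities satisfy \eqref{cons}. Define $U=(U^1,\dots,U^9)$ by
\[
 U=\big(\Gamma,\ \chi_0U^{in},\ (1-\chi_0)U^{out},\
 \chi(1+a)e^{i\vt},\ \chi(1-a)e^{-i\vt},\ \chi y+ic,\ \chi\big).
\]
The sixth and seventh components together contribute $\mu-\mu^0$, and the eighth
contributes $\nu-\nu^0$. So the flat K\"ahler form pulls back to
$d\mu\wedge d\vt+\nu\,dy\wedge db$, plus the contribution of $\Gamma$. Also, $U$
solves \eqref{res} for the flat metric when $y\notin[y_0,y_3]$.

At $b=0$, the vectors $U_\vt,U_y,U_b$ are linearly independent over $\C$ for all
$y>0$. Indeed, there $\Gamma_y=0$ and $\Gamma_b=-i$, so only $U_\vt$ and $U_y$
need to be considered. Outside $(y_0,y_3)$ use the determinants above. Inside,
$U_\vt$ is non-zero and its last two components vanish, while the last two
components $((\chi y)',\chi')$ of $U_y$ do not both vanish.

At $b=0$, moreover, the map $(U^2,\dots,U^9)$ is injective on $\T\times[0,\infty)$
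and never zero. The region $y_0<y<y_3$ is the one where $U^9\ne0$, and there
$y=U^8/U^9$ and $U^6+\overline{U^7}=2\chi e^{i\vt}$. For $y\le y_0$ we have
$U^2=e^{i\vt}J_0(y)\ne0$. For $y\ge y_3$ we have $U^2=0$ and
$U^4=e^{-i\vt}K_0(y)$. This map tends to $0$ as $y\to\infty$, and it is
continuous in $b$ uniformly in $(\vt,y)$.

Put $Y=(y_0/4,4y_3)$ and $Y_1=[y_0/2,2y_3]$. By compactness there is $b_0>0$
with the following two properties.
\begin{itemize}
\item $U$ embeds $\T\times Y\times(-b_0,b_0)$ onto a submanifold $\Sigma$ which is
{\it totally real}, meaning $T\Sigma\cap iT\Sigma=0$.
\item For $|b|<b_0$, the image of $\{y\in Y_1\}$ is at positive distance from the
image of $\{y\notin Y\}$.
\end{itemize}

\subsection{The metric}

Near a compact part of $\Sigma$ we use tubular coordinates $z=\sigma+\mathbf n$.
Here $\sigma\in\Sigma$ and $\mathbf n=i\xi+\eta$, with $\xi\in T_\sigma\Sigma$ and
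$\eta$ orthogonal to $T_\sigma\Sigma+iT_\sigma\Sigma$ in the flat metric. For a
real function $\varphi$, put
\[
 \Lev\varphi(v,v')=\nabla^2\varphi(v,v')+\nabla^2\varphi(iv,iv').
\]
Adding $\Lev\varphi$ to a K\"ahler metric gives a K\"ahler metric, provided the
sum is positive. We modify $\g^0$ twice in this way, each time in a thin
neighbourhood of a compact subset of $\Sigma\cap\{y\in Y_1\}$. By the second
property above, the image of $\{y\notin Y\}$ stays in the flat region.

{\it Step 1: the tangential part of $\mathcal R$.} Define a symmetric tensor $h$
on $\Sigma$ as follows. Choose $h_{yj}$ so that $(U^*\g^0+h)_{yj}$ is the sum of
the density $\g_{yj}$ from Lemma~\ref{glue} and the corresponding density of
$\Gamma$. These entries are supported in $y_0\le y\le y_3$. Put $h_{\vt b}=0$ and
$h_{\vt\vt}=h_{bb}=\Lambda\chi_1(y)$, where $\chi_1\ge0$ is supported in $Y_1$ and
equals $1$ on $[y_0,y_3]$. Since $\Pi>0$, for large $\Lambda$ the Hermitian form
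\begin{equation}\label{herm}
 |\xi'+i\xi|^2+h(\xi',\xi')+h(\xi,\xi),\qquad\xi,\xi'\in T\Sigma,
\end{equation}
is positive definite. It remains so when we multiply $h$ by a cutoff in $b$,
compactly supported in $(-b_0,b_0)$ and equal to $1$ for $|b|\le b_0/2$.

Let $\varphi_1=\frac12h_\sigma(\xi,\xi)$. On $\Sigma$, the value of
$\g^0+\Lev\varphi_1$ on the vector $\xi'+i\xi+\eta$ is \eqref{herm} plus
$|\eta|^2$. So this metric is positive near $\Sigma$. It induces $U^*\g^0+h$ on
$\Sigma$, and leaves the pullback of the K\"ahler form unchanged.

To localize, take a smooth $\varrho$ with values in $[0,1]$, equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
$\varrho_\delta=\varrho(\log|\mathbf n|/\log\delta)$. Since $\varphi_1$ and its
gradient vanish on $\Sigma$,
\[
 \Lev(\varrho_\delta\varphi_1)=\varrho_\delta\Lev\varphi_1+O(1/|\log\delta|).
\]
So for small $\delta$, $\g^1=\g^0+\Lev(\varrho_\delta\varphi_1)$ is a K\"ahler
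metric. By \eqref{cons}, the residual $\mathcal R$ for $\g^1$ is
$\g^1$-orthogonal to $\Sigma$ when $|b|\le b_0/2$. It vanishes for $y\notin Y_1$.

{\it Step 2: the normal part of $\mathcal R$.} Let $e$ be the linear form
$2\g^1(\mathcal R,\cdot)$, multiplied by a cutoff in $b$ which is supported in
$|b|<b_0/2$ and equals $1$ for $|b|\le b_0/4$. Then $e$ annihilates $T\Sigma$.
Let $l(\xi'+i\xi+\eta)=dy(\xi)$, so that $l(iU_y)=1$, and put
\[
 \varphi_2=\tfrac12e(\mathbf n)\,l(\mathbf n)^2-\tfrac13e(iU_y)\,l(\mathbf n)^3 .
\]
This function is $O(|\mathbf n|^3)$. On $\Sigma$, its third derivative vanishes
when any argument is tangent to $\Sigma$, and
$\nabla^3\varphi_2(v,iU_y,iU_y)=e(v)$ for all $v\in\C^9$. Cut $\varphi_2$ off
smoothly at $|\mathbf n|\sim\delta'$. Then $k=\Lev\varphi_2$ is $O(\delta')$, so
$\g=\g^1+k$ is a K\"ahler metric for small $\delta'$.

On $\Sigma$ we have $k=0$, so $\g=\g^1$ there. By the formula for the Christoffel
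symbols, passing from $\g^1$ to $\g$ changes $\g(D_yU_y,v)$ by
\[
 (\p_{U_y}k)(U_y,v)-\tfrac12(\p_vk)(U_y,U_y)
 =-\tfrac12\nabla^3\varphi_2(v,iU_y,iU_y)=-\tfrac12e(v).
\]
Thus \eqref{res} holds for the metric $\g$, for all $y$ and all $|b|\le b_0/4$.

\medskip\noindent{\it Proof of Theorem~\ref{thm:blowup}.}
The metric $\g$ is flat outside a compact set, and $U$ is bounded. Take a large
cube containing both that set and the image of $U$, and identify its opposite
faces. This gives a K\"ahler metric on a complex torus, for which \eqref{ansatz}
solves \eqref{SM} on $[-b_0/4,0)$. The solution is smooth at $r=0$, because $U$
is smooth and even in $y$ there. At each time it converges to a point as
$r\to\infty$, exponentially and with all derivatives, so it is regular. Finally,
$\g_{yy}=\Pi+|\Gamma_y|^2$, that is,
\[
 |\nabla u|^2=t^{-2}\Pi(r/|t|)+\big|\p_re^{it\Delta}e^{-r^2/4}\big|^2 .
\]
The last term is bounded, and the theorem follows. $\Box$

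\begin{thebibliography}{99}

\bibitem{BIKT1} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru,
{\it Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical
Sobolev spaces}. Ann. of Math. {\bf 173} (2011) 1443--1506.

\bibitem{BIKT2} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru,
{\it Equivariant Schr\"odinger maps in two spatial dimensions}.
Duke Math. J. {\bf 162} (2013) 1967--2025.

\bibitem{BIKT3} I. Bejenaru, A. Ionescu, C. Kenig, D. Tataru,
{\it Equivariant Schr\"odinger maps in two spatial dimensions: the $\Hy^2$
target}. Kyoto J. Math. {\bf 56} (2016) 283--323.

\bibitem{Bo} J. Bourgain,
{\it Refinements of Strichartz' inequality and applications to 2D-NLS with
critical nonlinearity}. Int. Math. Res. Not. (1998) 253--283.

\bibitem{C} T. Cazenave, {\it Semilinear Schr\"odinger Equations}.
Courant Lecture Notes {\bf 10}, AMS (2003).

\bibitem{CSU} N.-H. Chang, J. Shatah, K. Uhlenbeck, {\it Schr\"odinger maps}.
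Comm. Pure Appl. Math. {\bf 53} (2000) 590--602.

\bibitem{CK} M. Christ, A. Kiselev,
{\it Maximal functions associated to filtrations}.
J. Funct. Anal. {\bf 179} (2001) 409--425.

\bibitem{CH} P.-H. Chung, D. Han,
{\it Nonscattering relative solitary waves below $4\pi$ for two-dimensional
Schr\"odinger maps}. Preprint (2026) arXiv:2612.05966.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao,
{\it Global well-posedness and scattering for the energy-critical nonlinear
Schr\"odinger equation in $\R^3$}. Ann. of Math. {\bf 167} (2008) 767--865.

\bibitem{D} Q. Ding, {\it On the 1+2 dimensional Landau-Lifshitz equation}.
Preprint (2005) arXiv:math/0504288.

\bibitem{GK} S. Gustafson, E. Koo,
{\it Global well-posedness for 2D radial Schr\"odinger maps into the sphere}.
Preprint (2011) arXiv:1105.5659.

\bibitem{H} S. Helgason,
{\it Differential Geometry, Lie Groups, and Symmetric Spaces}.
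Academic Press (1978).

\bibitem{KM} C. Kenig, F. Merle,
{\it Global well-posedness, scattering and blow-up for the energy-critical,
focusing, non-linear Schr\"odinger equation in the radial case}.
Invent. Math. {\bf 166} (2006) 645--675.

\bibitem{KTV} R. Killip, T. Tao, M. Visan,
{\it The cubic nonlinear Schr\"odinger equation in two dimensions with radial
data}. J. Eur. Math. Soc. {\bf 11} (2009) 1203--1258.

\bibitem{KV} R. Killip, M. Visan,
{\it Nonlinear Schr\"odinger equations at critical regularity}.
Clay Math. Proc. {\bf 17}, AMS (2013) 325--437.

\bibitem{Li} Z. Li,
{\it Global Schr\"odinger map flows to K\"ahler manifolds with small data in
critical Sobolev spaces: energy critical case}.
J. Eur. Math. Soc. {\bf 25} (2023) 4879--4969.

\bibitem{MRR} F. Merle, P. Rapha\"el, I. Rodnianski,
{\it Blowup dynamics for smooth data equivariant solutions to the critical
Schr\"odinger map problem}. Invent. Math. {\bf 193} (2013) 249--365.

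\bibitem{MV} F. Merle, L. Vega,
{\it Compactness at blow-up time for $L^2$ solutions of the critical nonlinear
Schr\"odinger equation in 2D}. Int. Math. Res. Not. (1998) 399--425.

\bibitem{P} G. Perelman,
{\it Blow up dynamics for equivariant critical Schr\"odinger maps}.
Comm. Math. Phys. {\bf 330} (2014) 69--105.

\bibitem{St} M. Struwe,
{\it Radially symmetric wave maps from $(1+2)$-dimensional Minkowski space to
general targets}. Calc. Var. PDE {\bf 16} (2003) 431--437.

\bibitem{T} T. Tao,
{\it Finite time blowup for a supercritical defocusing nonlinear Schr\"odinger
system}. Anal. PDE {\bf 11} (2018) 383--438.

\bibitem{TVZ} T. Tao, M. Visan, X. Zhang,
{\it Minimal-mass blowup solutions of the mass-critical NLS}.
Forum Math. {\bf 20} (2008) 881--919.

\bibitem{W} X. Wei,
{\it Non-scattering Schr\"odinger maps below the harmonic-map energy}.
Preprint (2026) arXiv:2612.00980.

\end{thebibliography}
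\end{document}
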